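\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}

\title{An Alexandrov theorem for asymptotically conical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Riemannian manifolds that are $C^3$-asymptotic to a cone with non-negative Ricci curvature and positive scalar curvature. We show that every connected closed embedded constant mean curvature hypersurface that leaves a fixed compact set is a leaf of the canonical foliation. This holds in all dimensions and with no assumption on stability, topology, or the size of the mean curvature. It strengthens the uniqueness theorem of O. Chodosh, M. Eichmair, and A. Volkmann for stable surfaces in dimension three. The conclusion can fail if the scalar curvature of the cone has a zero, or if $C^3$ is replaced by $C^{2,\alpha}$.
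\end{abstract}

\maketitle

\section{Introduction}

By Alexandrov's theorem, the connected closed embedded constant mean curvature (CMC) hypersurfaces of Euclidean space are round spheres. S. Brendle \cite{Brendle} has proved a counterpart for a large class of warped products. When the model geometry is attained only at infinity, the uniqueness theorems of G. Huisken and S.-T. Yau \cite{HY} and their successors \cite{QT,CE,EK} concern volume preserving stable surfaces. So does the uniqueness theorem of O. Chodosh, M. Eichmair, and A. Volkmann \cite{CEV} for asymptotically conical $3$-manifolds. We show here that in the conical case stability is not needed, in any dimension. \\

Let $m\geq 3$. The cone over a connected closed Riemannian manifold $(L,g_L)$ of dimension $m-1$ is $C=(0,\infty)\times L$ with the metric $g_C=dr^2+r^2g_L$. A smooth Riemannian manifold $(M,g)$ is asymptotically conical with link $(L,g_L)$ if the complement of a compact set is identified with $(1,\infty)\times L$ in such a way that
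\begin{equation}\label{expansion}
g=g_C+o(1)\qquad\text{as } r\to\infty .
\end{equation}
The expansion holds in $C^k$ if $r^\ell|\nabla^\ell(g-g_C)|\to0$ for $\ell\le k$, where the norm and the connection are those of $g_C$. Expansions in $C^{k,\alpha}$ are defined by the corresponding weighted H\"older norms. Let $B_s$ be the complement of $[s,\infty)\times L$ in $M$. For a closed CMC hypersurface $\Sigma$, we let $\overline r(\Sigma)=\inf\{s>1:\Sigma\subset B_s\}$ and write $H(\Sigma)$ for the absolute value of the sum of the principal curvatures.

We use the following conditions, where $R_L$ is the scalar curvature of the link:
\begin{align}
&\Ric_L\geq (m-2)g_L, \label{ricci}\\
&R_L>(m-1)(m-2), \label{scalar}\\
&\text{no non-empty open subset of $(C,g_C)$ is flat.} \label{noflat}
\end{align}
The first says that the cone has non-negative Ricci curvature. The second says that its scalar curvature $R_C=r^{-2}(R_L-(m-1)(m-2))$ is positive, and it implies the third.

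Suppose that \eqref{ricci} and \eqref{noflat} hold and that \eqref{expansion} holds in $C^{2,\alpha}$. By \cite[Theorem 1 and Remark 2]{CEV}, the end of $M$ is foliated by volume preserving stable CMC hypersurfaces $\{\Sigma_V\}_{V>V_0}$. This is the \emph{canonical foliation}. Moreover, there is $\delta>0$ such that, if $B_s$ has volume $V>V_0$, then $\Sigma_V$ is the only CMC hypersurface that encloses volume $V$ and has the form $\{(s(1+u(q)),q):q\in L\}$ with $u\in C^{2,\alpha}(L)$ and $|u|\le\delta$.

\begin{theorem}[Uniqueness of closed embedded CMC hypersurfaces]\label{thm:main}
Let $(M,g)$ be asymptotically conical of dimension $m\geq3$. Assume that \eqref{expansion} holds in $C^3$ and that the link satisfies \eqref{ricci} and \eqref{scalar}. There is $r_0>1$ such that every connected closed embedded CMC hypersurface that is not contained in $B_{r_0}$ is a leaf of the canonical foliation.
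\end{theorem}

The closest earlier result that we know is \cite[Theorem 6]{CEV}. There $m=3$, the expansion holds in $C^{2,\alpha}$, conditions \eqref{ricci} and \eqref{noflat} hold, and the scalar curvature of $g$ is at least $-O(r^{-2-\epsilon})$. The surface is assumed to be volume preserving stable and disjoint from a large compact set, and it is shown to be either a leaf or close to an outlying geodesic sphere. In Theorem \ref{thm:main} the hypersurface may be unstable and may pass through the compact part of $M$, and there is no second alternative. For the related question of uniqueness of large isoperimetric regions, see \cite[Theorem 3]{CEV} and the work of G. Antonelli, M. Pozzetta, and D. Semola \cite{APS}.

\begin{rmk}
Given \eqref{ricci}, condition \eqref{scalar} is sharp. If it fails at a single point, there are counterexamples with the same link whose expansion holds in every $C^k$. For every link there are counterexamples whose expansion holds in $C^{2,\alpha}$ for all $\alpha<1$. See Appendix \ref{app}.
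\end{rmk}

Theorem \ref{thm:main} is the combination of the next two results.

\begin{theorem}[Uniqueness at the scale of the cone]\label{thm:bounded}
Assume that \eqref{expansion} holds in $C^{2,\alpha}$ and that \eqref{ricci} and \eqref{noflat} hold. For every $\beta>0$ there is $r_0>1$ such that every connected closed embedded CMC hypersurface with $\overline r(\Sigma)>r_0$ and $\overline r(\Sigma)H(\Sigma)\le\beta$ is a leaf of the canonical foliation.
\end{theorem}

Condition \eqref{noflat} is needed here, as the dilates of a round sphere in a flat part of the cone show. The proof builds on the approach of S. Montiel and A. Ros \cite{MR} to Alexandrov's theorem. F. Maggi and M. Santilli \cite{MS} have proved a related compactness theorem in Brendle's warped products.

\begin{theorem}[Bound for the mean curvature]\label{thm:bound}
Assume that \eqref{expansion} holds in $C^3$ and that \eqref{scalar} holds. There are $r_0,\beta>1$ such that $\overline r(\Sigma)H(\Sigma)\le\beta$ for every connected closed embedded CMC hypersurface with $\overline r(\Sigma)>r_0$.
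\end{theorem}

This is the main step. We test the first variation with a rapidly growing radial vector field, and we split the result according to the components of an inner parallel set. The nearly round components contribute positively because the scalar curvature decreases outward. This force on small spheres is known from the work of R. Ye \cite{Ye}, A. Butscher and R. Mazzeo \cite{BM}, and P. Laurain \cite{Laurain}. We detect such components through the deficit in the Heintze--Karcher inequality, in the spirit of \cite{CM,JN}. The other components may be arbitrarily complicated. For them we use an inequality for Euclidean domains, Lemma \ref{lem:chord}.

Finally, under the assumptions of \cite[Theorem 6]{CEV} on the link and the expansion, that theorem extends to all dimensions without its hypotheses on the scalar curvature of $g$ and on avoiding a compact set.

\begin{theorem}[Volume preserving stable CMC hypersurfaces]\label{thm:stable}
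Let $(M,g)$ be as in Theorem \ref{thm:bounded} and let $\epsilon>0$. There is $r_0>1$ with the following property. Let $\Sigma$ be a connected closed embedded volume preserving stable CMC hypersurface with $\overline r(\Sigma)>r_0$ that is not a leaf. Then $\overline r(\Sigma)H(\Sigma)>1/\epsilon$ and, after lengths are multiplied by $H(\Sigma)/(m-1)$, $\Sigma$ is $\epsilon$-close in $C^1$ to a geodesic sphere of radius one.
\end{theorem}

\section{Preliminary lemmas}

Let $n=m-1$. In all proofs we consider a sequence of connected closed embedded CMC hypersurfaces $\Sigma$ with $\overline r(\Sigma)\to\infty$. We omit the index and pass to subsequences freely. Assertions are meant for large index. The constants $c>0$ and those implicit in $O(\cdot)$ and $\lesssim$ do not depend on the index. We write $|\cdot|$ for area or volume, $B(p,s)$ for geodesic balls, and $\tr_S$ for the trace over the tangent space of a hypersurface $S$.

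The maximum principle at an outermost point gives $\overline r(\Sigma)H(\Sigma)\geq n-o(1)$. We multiply $g$ by $(H(\Sigma)/n)^2$ and $r$ by $H(\Sigma)/n$, and we keep the same names. Now $\Sigma$ has mean curvature $n$, and the maximum of $r$ on $\Sigma$ is
\[
\lambda=\overline r(\Sigma)H(\Sigma)/n\geq1-o(1).
\]
Let $a\in(0,\lambda/8]$ be such that $a/H(\Sigma)\to\infty$. On $\{r>a\}$ the error in \eqref{expansion} tends to zero along the sequence, and $X=r\nabla r$ satisfies $\nabla X=g+o(1)$. From now on $\nabla$ refers to $g$.

Let $\Sigma'$ be the component of $\Sigma\cap\{r>a\}$ through an outermost point. Every loop in $\{r>a\}$ can be pushed outward until it misses $\Sigma'$. Hence $\Sigma'$ separates $\{r>a\}$ into two components. Let $\Omega$ be the bounded one. The mean curvature with respect to its outward normal $\nu$ is $n$, so that
\begin{equation}\label{firstvar}
\int_{\Sigma'}\tr_\Sigma\nabla Z=n\int_\Omega\dv Z
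\end{equation}
for all vector fields $Z$ supported in $\{r>a\}$.

\begin{lemma}\label{lem:area}
We have $|\Sigma'\cap\{r\geq2a\}|\le(m+o(1))|\Omega|+O(a^m)$. If $y\in\Sigma'$, $r(y)\geq2a$, and $s\le\min\{1,r(y)/4\}$, then $|\Sigma'\cap B(y,s)|\gtrsim s^n$.
\end{lemma}
\begin{proof}
Use $Z=\chi(r)X$ in \eqref{firstvar}, where $\chi$ increases from $0$ to $1$ in $(a,2a)$ and $\chi'\lesssim 1/a$. Since $\tr_\Sigma\nabla Z\geq(n-o(1))\chi$, this gives the first estimate. The second is the monotonicity formula \cite{Simon}.
\end{proof}

Let $d=\dist(\cdot,\Sigma')$ on $\Omega$ and $d=0$ on $\{r>a\}\setminus\Omega$. For $y\in\Sigma'$ with $r(y)>2a$, let $\gamma_y(t)=\exp_y(-t\nu)$. Let $\tau(y)$ be the supremum of the $t$ with $d(\gamma_y(t))=t$ and $\gamma_y([0,t])\subset\{r>2a\}$. We call $\gamma_y((0,\tau(y)))$ the \emph{ray} from $y$. The rays are disjoint. Their union $\Omega^*\subset\Omega$ contains almost every point of $\Omega$ that is joined to $\Sigma'$ by a shortest geodesic lying in $\{r>2a\}$. Let $J(y,t)$ be the Jacobian of $(y,t)\mapsto\gamma_y(t)$ for $t<\tau(y)$, let $J=0$ for $t\geq\tau(y)$, and put
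\[
\xi(y,t)=(1-t)_+^n-J(y,t),\qquad 0\le t\le2 .
\]

\begin{lemma}[\cite{HK}]\label{lem:HK}
Assume that $\Ric\geq-n\kappa g$ on $\{r>2a\}$, where $0<\kappa=o(1)$. Then $\tau\le1+O(\kappa)$ and $\xi\geq-O(\kappa t^2)$. Along each ray,
\[
-\Delta d\geq\frac{n}{1-t+O(\kappa t)} .
\]
\end{lemma}
\begin{proof}
Along a ray $\Delta d=\partial_t\log J$. The function $j=J^{1/n}$ satisfies $j''\le\kappa j$, $j(0)=1$, and $j'(0)=-1$. Compare $j$ and $j'/j$ with the solution of $j''=\kappa j$ that has the same initial data.
\end{proof}

The next lemma is about Euclidean space. Its proof shows that the flux of a CMC boundary through a hyperplane, in the sense of \cite{KKS}, has a sign. It is motivated by Alexandrov reflection and by continuous Steiner symmetrization \cite{Brock}.

\begin{lemma}\label{lem:chord}
Let $G\subset\R^m$ be a bounded open set with smooth boundary of mean curvature $H$. For every constant symmetric matrix $B\geq0$ and every $h\in\R$,
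\[
\int_{\partial G}\tr_{\partial G}B\geq(\tr B)\Big(h|G|-\diam(G)\int_{\partial G}(h-H)_+\Big).
\]
\end{lemma}
\begin{proof}
By linearity we may take $B=e_m\otimes e_m$, so that $\tr_{\partial G}B=1-\nu_m^2$. Approximating a defining function in $C^2$ by polynomials, we may assume that $G$ is semialgebraic. For $x\in G$ let $\pi(x)$ be the nearest point of $\partial G$ on the vertical line through $x$, the upper one in case of a tie.

Let $t$ be a regular value of $x_m$ on $\partial G$ and let $G_t=G\cap\{x_m=t\}$. On $G_t$ let $u(x)=|\pi(x)-x|$ and let $V$ be the horizontal part of $\nu\circ\pi$. These maps are bounded and semialgebraic. We can therefore stratify $\overline{G_t}$ so that on the open strata $\pi$ is smooth and $\nu_m\circ\pi\neq0$, and so that $\pi$ has smooth one-sided limits along the strata of codimension one. On the open strata,
\[
V=-\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}\qquad\text{and}\qquad\dv V=H\circ\pi .
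\]

Let $\Gamma\subset G_t$ be a stratum of codimension one. After refining, we can label its sides so that the limits of $u$ satisfy either $u_1<u_2$ or $u_1=u_2$ on all of $\Gamma$. Let $N$ be the unit normal pointing to side $2$. We claim that $V_2\cdot N\geq V_1\cdot N$ at each $z\in\Gamma$. We may assume that $V_1\cdot N>-1$. Take a ball outside $G$ that touches $\partial G$ at $\pi_1(z)$. For small $s>0$ it meets the vertical line through $z+sN$. This is clear if $\nu(\pi_1(z))$ is not horizontal. If it is horizontal, it is normal to $\Gamma$ and hence equal to $N$. Thus $u(z+sN)$ is at most the vertical distance to this ball. It follows that $u_1=u_2$ and that the one-sided slopes of $u$ in direction $N$ satisfy $-\infty\le q_2\le q_1<\infty$. The claim follows, because
\[
V_i\cdot N=-q_i\,(1+|\nabla^\Gamma u_1|^2+q_i^2)^{-1/2},
\]
with the value $1$ when $q_i=-\infty$.

Along $\partial G_t$, the outward component of $V$ is at most $(1-\nu_m^2)^{1/2}$. Indeed, equality holds where $\nu_m\neq0$, and $|V|\le1$. The divergence theorem on the open strata now gives
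\[
\int_{\partial G_t}(1-\nu_m^2)^{1/2}\geq\int_{G_t}H\circ\pi .
\]
By the coarea formula, $\int_{\partial G}(1-\nu_m^2)\geq\int_GH\circ\pi$. Integration along vertical lines gives $\int_G(h-H\circ\pi)_+\le\diam(G)\int_{\partial G}(h-H)_+$, and the lemma follows.
\end{proof}

\emph{For the rest of this section, $(M,g)$ is as in Theorem \ref{thm:bound}, $\lambda\to\infty$, and $a=\lambda/8$.} Lemma \ref{lem:HK} applies with $\kappa=O(\lambda^{-2})$. It shows that $d$ omits the value $2$ on the connected set $\{r\geq\lambda/3\}$, so $d<2$ there. In this region the rays cover $\Omega$ except for the cut locus, which is a closed null set. The function $d$ is smooth on $\Omega$ away from the cut locus, and it is semiconcave with $\nabla^2d\le O(1/d)g$; see \cite{MM}.

Around each point $p$ with $\lambda/3\le r(p)\le2\lambda$ there are coordinates $x$, defined for $|x|\le c\lambda$, with
\begin{equation}\label{coords}
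g_{ij}(0)=\delta_{ij},\quad\partial g(0)=0,\quad\partial^2g=O(\lambda^{-2}),\quad\partial^3g=O(\lambda^{-3}),
\end{equation}
and with $\partial^3g(x)-\partial^3g(0)=o(\lambda^{-3})$ for $|x|\le3$. They are obtained from a finite atlas of $[1/4,3]\times L$ by a quadratic change of variables and a dilation.

We put
\[
\eta=(\log\lambda)^2,\qquad\sigma_0=\eta^{-4},\qquad\phi=(r/\lambda)^\eta,\qquad Y=\phi X,
\]
and $A=\nabla Y=\phi\nabla X+\eta\phi\,dr\otimes dr$. Note that every power of $\eta$ is small compared to every positive power of $\lambda$. Let $R$ be the scalar curvature of $g$. On $\{\lambda/3\le r\le3\lambda\}$ we have
\begin{equation}\label{A}
A\geq\tfrac34\phi g,\qquad|\nabla^kA|\lesssim\eta^{k+1}\lambda^{-k}\phi\quad(k\le2),\qquad Y(R)\le-c\lambda^{-2}\phi .
\end{equation}
The last inequality follows from $r\partial_rR_C=-2R_C$, from \eqref{scalar}, and from the expansion in $C^3$. For a symmetric tensor $B$, define
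\[
Q_B(y)=\tr_\Sigma B(y)-n\int_0^2\tr B(\gamma_y(t))J(y,t)\,dt,\qquad D(y)=\lambda^{-2}+\int_0^2|\xi(y,t)|\,dt .
\]
The definitions and Lemma \ref{lem:HK} give
\begin{equation}\label{D}
Q_g=nmD+O(\lambda^{-2}),\qquad(1-\tau)_+^m\le mD,\qquad 1\le mD+m\int_0^2J\,dt .
\end{equation}
Let $\Sigma^+=\Sigma'\cap\{r\geq\lambda/2\}$. By Lemma \ref{lem:area}, $|\Sigma'\cap\{r\geq\lambda/4\}|\lesssim\lambda^m$. Since $(3/4)^\eta$ decays faster than any power of $\lambda$, the region $\{r\le3\lambda/4\}$ contributes $O(\lambda^{-3})$ to each of the integrals with weight $\phi$ below.

\begin{lemma}\label{lem:bubble}
There is $\theta=\theta(m)>0$ with the following property. Let $y\in\Sigma^+$ be such that $\tau(y)>\sigma_0$ and $\int_{\Sigma'\cap B(y,5)}D\le\lambda^{-1/6}$. Then $\gamma_y(\sigma_0)$ lies in a ball $B(p,1-\sigma_0/2)$ on which
\begin{equation}\label{round}
|d+\dist(p,\cdot)-1|\le\lambda^{-\theta}.
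\end{equation}
\end{lemma}
\begin{proof}
Let $\epsilon=\lambda^{-1/(7m)}$. The rays that meet $B(\gamma_y(\sigma_0),\sigma_0/8)\subset\Omega$ start in $B(y,5)$. Since $J\lesssim1$, their starting points have total area $\gtrsim\sigma_0^m$. One of them thus has $D\lesssim\sigma_0^{-m}\lambda^{-1/6}$, and so $\tau>1-\epsilon$ by \eqref{D}. Let $p$ be its point at time $1-\epsilon$ and let $\varrho=\dist(p,\cdot)$. Then $\varrho(\gamma_y(\sigma_0))\le1-3\sigma_0/4$.

The function $v=d+\varrho-1+\epsilon$ is non-negative on $B(p,1-\epsilon)\subset\Omega$ and vanishes at $p$. In particular $1-d\le\varrho+\epsilon$. By Lemma \ref{lem:HK} and semiconcavity,
\[
\Delta v\le\frac n\varrho-\frac n{\varrho+2\epsilon}+O(\lambda^{-2})\lesssim\epsilon^{1/2}\varrho^{-3/2}
\]
in the sense of distributions. Hence
\[
\frac{d}{ds}\Big(s^{-n}\int_{\partial B(p,s)}v\Big)\lesssim\epsilon^{1/2}s^{-1/2},
\]
and $\int_{B(p,1-\epsilon)}v\lesssim\epsilon^{1/2}$. As $v$ is $2$-Lipschitz, $(\sup v)^{m+1}\lesssim\epsilon^{1/2}$.
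\end{proof}

Consider a ball $B(p,1-\sigma_0/2)$ with $r(p)\geq2\lambda/5$ on which \eqref{round} holds, and let $\varrho=\dist(p,\cdot)$. Let $e$ be the initial direction of a shortest geodesic to $\Sigma'$ from a point with $1/2\le\varrho\le1-3\sigma_0/4$. Following the geodesic for time $\lambda^{-\theta/2}$ and using \eqref{round}, we find $\langle e,\nabla\varrho\rangle\geq1-O(\lambda^{-\theta/2})$. Let
\[
\sigma\in[\sigma_0,2\sigma_0]\qquad\text{and}\qquad\rho=1-\sigma .
\]
It follows that $E=\{d>\sigma\}\cap B(p,1-\sigma_0/2)$ is a component of $\{d>\sigma\}$. In the coordinates \eqref{coords} at $p$, its boundary is a radial graph over $\{|x|=\rho\}$ with $C^{0,1}$ norm $O(\lambda^{-\theta/4})$. We call such components \emph{round}. Let $\Sigma_E$ be the set of points whose rays meet $E$. These sets are disjoint. Let $\Sigma_*$ be the complement of their union in $\Sigma^+$.

\begin{lemma}\label{lem:round}
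For almost every $\sigma\in(\sigma_0,2\sigma_0)$ and every round component $E$ of $\{d>\sigma\}$,
\[
\int_{\Sigma_E}Q_A\gtrsim\int_{\Sigma_E}\phi D .
\]
\end{lemma}
\begin{proof}
Choose $\sigma$ so that $\{d=\sigma\}$ meets the cut locus in a set of zero area. We use the coordinates at $p$, and we divide $\phi$, $Y$, and $A$ by $\phi(p)$.

Suppose first that $S=\partial E$ is any \emph{smooth} radial graph over $\{|x|=\rho\}$ with $C^1$ norm $O(\lambda^{-\theta/4})$. Write its mean curvature as $n/\rho+f$ and let
\[
F=\int_S|f|,\qquad T(B)=\int_S\tr_SB-\frac n\rho\int_E\tr B .
\]
The first variation formula reads $T(\cL_Zg)=2\int_Sf\langle Z,\nu\rangle$. Every symmetric tensor with affine coefficients has the form $\partial_iZ_j+\partial_jZ_i$, where $Z$ is a polynomial field of degree at most two with comparable coefficients. Applying this to the first order Taylor polynomials of $g$ and of the trace-free part $\mathring A$ of $A$, we obtain
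\begin{equation}\label{Tupper}
|T(g)|+\eta^{-3}|T(\mathring A)|\lesssim F+\lambda^{-2}.
\end{equation}

Next we bound $T(A)$ from below. The constant field $Y(0)$ has size $O(\lambda)$. Add to it a homogeneous quadratic field with coefficients $O(\lambda^{-1})$ that cancels the linear term of $Y^k(0)\partial_kg_{ij}$. The resulting field $K$ satisfies
\[
\cL_Kg=P+o(\lambda^{-2}),\qquad P_{ij}=\tfrac12Y^k(0)\,\partial_{kls}g_{ij}(0)\,x^lx^s=O(\lambda^{-2}).
\]
Since $\partial g(0)=0$, we have $\partial_{ij}P_{ij}-\partial_{jj}P_{ii}=Y(R)(p)$. The second and fourth moments of the unit sphere $\mathbb S^n$ give
\[
\int_{\mathbb S^n}(P_{ii}-P_{ij}x^ix^j)-n\int_{|x|<1}P_{ii}=-\frac{|\mathbb S^n|}{m(m+2)}Y(R)(p).
\]
As $S$ tends to $\mathbb S^n$ in $C^1$, \eqref{A} yields $T(\cL_Kg)\gtrsim\lambda^{-2}$. On the other hand, $Y-K=A(0)x+O(\eta^2/\lambda)$, so that $1/2\le\langle Y-K,\nu\rangle\lesssim\eta$ on $S$. Since $2A=\cL_Yg$, we conclude that
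\begin{equation}\label{Tlower}
T(A)\geq c(F+\lambda^{-2})-O(\eta)\int_Sf_- .
\end{equation}

We also need that, for odd polynomials $\Pi$ of degree at most three with bounded coefficients,
\begin{equation}\label{odd}
\Big|\int_S\Pi(\nu)\Big|\lesssim F^{1/2}+\lambda^{-2}.
\end{equation}
Write $S$ as the radial graph of $\rho e^u$ about the Euclidean barycenter of $E$. Then $\|u\|_{C^1(\mathbb S^n)}=o(1)$, and the projection of $u$ to the first spherical harmonics is $o(\|u\|_{L^2})$. The Euclidean area and volume are $\rho^n\int e^{nu}(1+|\nabla u|^2)^{1/2}$ and $\rho^m\int e^{mu}/m$. Varying $u$ in direction $\zeta$ and using \eqref{coords}, we get
\[
\Big|\int_{\mathbb S^n}\nabla u\cdot\nabla\zeta-nu\zeta\Big|\lesssim F\|\zeta\|_{L^\infty}+\big(o(1)\|u\|_{H^1}+\lambda^{-2}\big)\|\zeta\|_{H^1}.
\]
Take $\zeta=u-2\bar u$, where $\bar u$ is the mean of $u$. The left side is then $\gtrsim\|u\|_{H^1}^2$. Hence $\|u\|_{H^1}\lesssim F^{1/2}+\lambda^{-2}$, which implies \eqref{odd}.

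For $z\in S$, let $\gamma$ be the geodesic with $\gamma(\sigma)=z$ and $\gamma'(\sigma)=-\nu$, and put
\[
b(z)=\tr_{\gamma'(0)^\perp}A-n\int_0^\sigma(1-t)^n\tr A(\gamma(t))\,dt .
\]
By \eqref{A}, $1\le b\lesssim\eta$. Taylor expansion along $\gamma$ gives
\[
\rho^{-n}b=\rho\tr_SA+\rho^{-n}(1-\rho^m)\tr_S\mathring A+\sigma\eta^2\lambda^{-1}\Pi(\nu)+O(\sigma\eta^3\lambda^{-2}),
\]
where $\Pi$ is as in \eqref{odd} and is determined by $\nabla A(p)$ and $\sigma$. We integrate over $S$, noting that $\int_S\tr_S\mathring A=T(\mathring A)$. Since $\sigma\eta^3=o(1)$, the estimates \eqref{Tupper}, \eqref{Tlower}, and \eqref{odd} give
\begin{equation}\label{smoothcase}
\rho^{-n}\int_Sb-n\int_E\tr A\geq c\big(|T(g)|+\lambda^{-2}\big)-O(\eta)\int_Sf_- .
\end{equation}

We return to the actual boundary $S$ of $E$. It has an exterior ball of radius $\sigma$ at every point, so its graph function is semiconcave. The graphs of the mollifications of this function have mean curvature bounded below, uniformly in the mollification parameter. They converge smoothly away from the cut locus, where $f\geq-O(\sigma\lambda^{-2})$ by Lemma \ref{lem:HK}. By dominated convergence, \eqref{smoothcase} holds for $S$ with $O(\sigma\lambda^{-2})$ in place of $\int_Sf_-$. This term can be absorbed.

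Finally, since $\rho^n=J(y,\sigma)+\xi(y,\sigma)$, the area formula gives
\begin{equation}\label{collar}
\int_{\Sigma_E}Q_A=\rho^{-n}\int_Sb-n\int_E\tr A+\int_{\Sigma_E}\Big(\rho^{-n}\xi(y,\sigma)\,b(\gamma_y(\sigma))+n\int_0^\sigma\xi\tr A\,dt\Big).
\end{equation}
Let $I=\int_{\Sigma_E}(|\xi(y,\sigma)|+\int_0^\sigma|\xi|\,dt)$. Then $|\Sigma_E|\lesssim1+I$. By Lemma \ref{lem:HK}, the last integral in \eqref{collar} is at least $I-O(\eta\sigma^2\lambda^{-2})|\Sigma_E|$. Therefore
\[
\int_{\Sigma_E}Q_A\gtrsim|T(g)|+I+\lambda^{-2}.
\]
The identity \eqref{collar} with $g$ in place of $A$ reads $\int_{\Sigma_E}Q_g=\rho T(g)+O(I)$. By \eqref{D}, $\int_{\Sigma_E}D\lesssim|T(g)|+I+\lambda^{-2}$.
\end{proof}

\begin{lemma}\label{lem:rest}
For almost every $\sigma\in(\sigma_0,2\sigma_0)$,
\[
\int_{\Sigma_*}Q_A\geq\int_{\Sigma_*}\phi\,(D-\lambda^{-1/5})-O(\lambda^{-3}).
\]
\end{lemma}
\begin{proof}
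Let $\ell=\lambda^{1/4}$. Fix $p$ with $2\lambda/3\le r(p)\le2\lambda$ and put
\[
U=B(p,\ell^2),\qquad U'=U\setminus B(p,\ell^2-4\ell).
\]
In the coordinates at $p$, both $g_{ij}-\delta_{ij}$ and $\partial g$ are $O(\lambda^{-1})$ on $U$. Choose a smooth function $\psi\geq0$ that vanishes on $B(p,\ell^2-3\ell)$, equals $2$ outside $B(p,\ell^2-\ell)$, and satisfies $|\partial\psi|+|\partial^2\psi|\lesssim1/\ell$. Let $d_*=\sigma_0$ on the round components of $\{d>\sigma_0\}$ and $d_*=d$ elsewhere. On $U$ let $\Phi=d_*-\psi$. The set $\{\Phi>\sigma_0\}$ is relatively compact in $U$, and $d_*=d\geq\Phi$ on it.

Semiconcavity gives $|\nabla^2d|\lesssim|\Delta d|+\eta^4$ on this set, away from the cut locus. By Lemma \ref{lem:HK}, the Euclidean mean curvature of $\{\Phi=\sigma\}$ at such points is
\[
-\Delta d+O(\ell^{-1})(1+|\nabla^2d|)\geq h_\sigma:=\frac n{1-\sigma}-\frac{\eta^4}{c\,\ell}.
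\]
Let $B$ be a constant symmetric matrix with eigenvalues in $[0,1]$. Apply Lemma \ref{lem:chord} with $h=h_\sigma$ to the regular superlevel sets $\{\Phi_\epsilon>\sigma\}$ of mollifications of $\Phi$, and integrate in $\sigma$ over a compact subinterval of $(\sigma_0,2\sigma_0)$. By the coarea formula, the error term is a bounded multiple of the integral of $(h_{\Phi_\epsilon}-H)_+|\partial\Phi_\epsilon|$, where $H$ is the mean curvature of the level sets. This integrand is bounded uniformly in $\epsilon$ by semiconcavity, and it tends to zero away from the cut locus. Letting $\epsilon\to0$, we obtain the Euclidean inequality
\[
\int_{\{\Phi=\sigma\}}\tr_{\{\Phi=\sigma\}}B\geq h_\sigma(\tr B)\,|\{\Phi>\sigma\}|
\]
for almost every $\sigma$.

We express both sides by rays. Only rays from $\Sigma_*\cap U$ meet $\{\Phi\geq\sigma\}$. Each crosses $\{\Phi=\sigma\}$ at most once and almost orthogonally. Thus the rays from $U'$ contribute $O(|\Sigma_*\cap U'|)$ to both sides. Along the other rays $\psi=0$. For almost every $\sigma$, this gives
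\[
\int_{\Sigma_*\cap U}\Big(J(y,\sigma)\tr_\Sigma B-\frac n\rho(\tr B)\int_\sigma^2J\,dt\Big)\geq-O(1)|\Sigma_*\cap U'|-O(\eta^4/\ell)|\Sigma_*\cap U| .
\]
By Lemma \ref{lem:HK}, $\rho^{-n}J(y,\sigma)\le1+O(\lambda^{-2})$ and
\[
\int_0^2J\,dt-\rho^{-m}\int_\sigma^2J\,dt=(\rho^{-m}-1)\int_\sigma^2\xi\,dt-\int_0^\sigma\xi\,dt\le O(\sigma D+\lambda^{-2}).
\]
Hence $Q_B+O(\sigma D+\lambda^{-2})$ is at least $\rho^{-n}$ times the integrand above.

By \eqref{A}, we may take for $B$ a multiple of $A(p)-\frac12\phi(p)g(p)$, a non-negative matrix of size $O(\eta\phi(p))$. On $B(p,\ell^2+2)$, both $A$ and $\phi$ vary by $O(\eta^2\ell^{-2}\phi(p))$. We use \eqref{D} for the remaining term $\frac12\phi(p)Q_g$. Since $\eta\sigma=o(1)$ and $nm/2\geq3$, we arrive at
\[
\int_{\Sigma_*\cap U}(Q_A-\phi D)\geq-O(\eta)\int_{\Sigma_*\cap U'}\phi-O(\eta^5/\ell)\int_{\Sigma_*\cap U}\phi .
\]
By Fubini's theorem, for almost every $\sigma$ this holds for almost every $p$. Integrate in $p$ and divide by the volume of the Euclidean ball of radius $\ell^2$. For $y\in\Sigma_*$ with $r(y)\geq3\lambda/4$, the set of $p$ with $y\in U$ has normalized volume $1+O(\lambda^{-1})$, and the set of $p$ with $y\in U'$ has normalized volume $O(1/\ell)$. The lemma follows, because $|Q_A|+\phi D\lesssim\eta\phi$ and $\eta^5/\ell=o(\lambda^{-1/5})$.
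\end{proof}

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:bounded} with the constant $\beta$ of Theorem \ref{thm:bound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bounded}]
Consider a sequence for which $\lambda$ is bounded. We show that its members are eventually leaves. The rescaled manifolds converge to the completed cone $C\cup\{o\}$ in the pointed Gromov--Hausdorff sense, and in $C^{2,\alpha}$ away from the tip $o$. Let $a\to0$ so slowly that Lemma \ref{lem:HK} applies. This is possible by \eqref{ricci}.

We may assume that the closures of $\Sigma'$ converge to a compact connected set $K$. By Lemma \ref{lem:area}, we may also assume that $\Sigma'$ converges in $C$ to a non-zero varifold $W$ of finite mass and bounded mean curvature. Its support is $K\cap C$, which has zero volume. Finally, $d\to d_\infty$ locally uniformly in $C$. The set $\Omega_\infty=\{d_\infty>0\}$ is a union of components of $C\setminus K$. On it $d_\infty=\dist(\cdot,K)$, and $\Omega\to\Omega_\infty$ in measure.

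We first claim that
\begin{equation}\label{shadow}
|\Omega\setminus\Omega^*|=o(1).
\end{equation}
It suffices to show that, for almost every $x\in\Omega_\infty$, all shortest paths from $x$ to $K$ avoid $o$. The link is not the unit sphere, so $\diam L<\pi$ by the theorems of Myers and Cheng. Hence $o$ is not an interior point of a shortest path. It remains to consider the case where $o\in K$ and $x=(s,q)$ satisfies $\dist(x,K)=s$.

Since $W$ has finite mass and $|X|=r$, its first variation formula extends to the fields $\chi(r)X$ with $\chi$ constant near $0$. The monotonicity formula therefore holds at $o$ as in Euclidean space. Fix a tangent cone $W_0$ of $W$ at $o$. It is stationary in $C$. It is non-zero by Lemma \ref{lem:area}, since $K$ is connected. Its support is the cone over a compact set $\Gamma\subset L$.

The ball $B(x,s)$ misses $K$, and its dilates exhaust the cone over the open ball of radius $\pi/2$ about $q$. Thus $\dist_L(q,\Gamma)\geq\pi/2$. Suppose that the inequality is strict. Move $q$ slightly along a shortest geodesic to $\Gamma$, so that $\dist_L(q,\cdot)$ is smooth at the endpoint and has a value $t>\pi/2$ there. By \eqref{ricci}, its Laplacian at that point is at most $(n-1)\cot t<0$. So $W_0$ lies in the cone over $\{\dist_L(q,\cdot)\geq t\}$ and touches the boundary at a point of strict mean convexity. This contradicts the maximum principle for stationary varifolds \cite{White}. Hence $q$ lies in the null set $\{\dist_L(\cdot,\Gamma)=\pi/2\}$, and \eqref{shadow} follows.

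By Lemma \ref{lem:area} and \eqref{shadow},
\[
\int_{\Sigma'\cap\{r>2a\}}\int_0^2\xi\,dt=\frac1m|\Sigma'\cap\{r>2a\}|-|\Omega^*|\le o(1).
\]
As $\xi\geq-o(1)$, the integral of $|\xi|$ tends to zero. Moreover, the mass of $W$ is at most $m|\Omega_\infty|$, so $\Omega_\infty\neq\emptyset$. Let $\zeta\in C_c^\infty(\Omega_\infty)$. Then
\[
\int_{\Omega^*}m\zeta-(1-d)\langle\nabla d,\nabla\zeta\rangle=\int_{\Sigma'\cap\{r>2a\}}\int_0^2\big(m\,\zeta\circ\gamma_y-(1-t)(\zeta\circ\gamma_y)'\big)J\,dt .
\]
If $J$ is replaced by $(1-t)^n_+$, the inner integral equals $\zeta(y)=0$. Passing to the limit, we find that $w=\frac12(1-d_\infty)^2$ solves $\Delta w=m$ weakly in $\Omega_\infty$. So $w$ is smooth. Also $|\nabla w|^2=2w$, and $d_\infty\le1$ by Lemma \ref{lem:HK}. The Bochner formula gives
\[
m=\tfrac12\Delta|\nabla w|^2=|\nabla^2w|^2+\Ric(\nabla w,\nabla w),
\]
and hence $\nabla^2w=g_C$.

If $w$ had a critical point, the flow of $-\nabla w$ would contract a neighborhood to it by homotheties. This neighborhood would be flat, contrary to \eqref{noflat}. Thus $d_\infty<1$ and $d_\infty$ is smooth in $\Omega_\infty$. Its gradient lines are geodesics along which it increases at unit rate. They must reach $o$ in finite time, so they are radial. Now $m=\Delta w=1+n(1-d_\infty)/r$ shows that $d_\infty=1-r$ on $\Omega_\infty$. Therefore $\Omega_\infty=(0,1)\times L$.

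The mass of $W$ is thus at most $|L|$. By lower semicontinuity of perimeter, $W$ is the slice $\{1\}\times L$ with multiplicity one. Since $K$ is connected, it equals this slice, and so $\Sigma'=\Sigma$. By Allard's theorem \cite{Simon}, $\Sigma$ is a smooth graph over the slice whose $C^1$ norm tends to zero. By the uniqueness property recalled in the introduction, $\Sigma$ is a leaf.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
Suppose that there is a sequence with $\lambda\to\infty$. Use $Z=\chi(r)Y$ in \eqref{firstvar}, where $\chi$ increases from $0$ to $1$ in $(3\lambda/5,2\lambda/3)$. Expressing the volume integral by rays, we get $\int_{\Sigma^+}Q_A=O(\lambda^{-3})$. Choose $\sigma$ so that Lemmas \ref{lem:round} and \ref{lem:rest} both apply. Adding their conclusions gives
\begin{equation}\label{sum}
\int_{\Sigma^+}\phi D\lesssim\lambda^{-1/5}\int_{\Sigma_*}\phi+\lambda^{-3}.
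\end{equation}

Let $y\in\Sigma_*$. If $\tau(y)\le\sigma$, then $D(y)\gtrsim1$ by \eqref{D}. If $\tau(y)>\sigma$, the ray from $y$ enters a component of $\{d>\sigma\}$ that is not round. Then $\int_{\Sigma'\cap B(y,5)}D>\lambda^{-1/6}$ by Lemma \ref{lem:bubble}, and \eqref{D} gives
\[
|\Sigma'\cap B(y,1)|\le m\int_{\Sigma'\cap B(y,1)}D+m|B(y,3)|\lesssim\lambda^{1/6}\int_{\Sigma'\cap B(y,5)}D .
\]
We multiply by $\phi(y)$ and sum over a maximal $1$-separated set of such points. The balls $B(y,5)$ have bounded overlap, and $\phi$ is nearly constant on each. The two cases together give
\[
\int_{\Sigma_*}\phi\lesssim\lambda^{1/6}\int_{\Sigma^+}\phi D+\lambda^{-3}.
\]
With \eqref{sum}, this yields $\int_{\Sigma^+}\phi D\lesssim\lambda^{-3}$. But $D\geq\lambda^{-2}$, and $\phi\geq1/2$ on the unit ball about an outermost point. By Lemma \ref{lem:area}, $\int_{\Sigma^+}\phi D\gtrsim\lambda^{-2}$. This is a contradiction.
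\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
By Theorem \ref{thm:bounded}, it suffices to consider a sequence with $\lambda\to\infty$. Let $a=\lambda/8$. We first bound the diameter by playing stability against polynomial area growth, an idea that goes back to \cite{AdC}; see also \cite{Niu}.

The potential of the Jacobi operator is at least $n-o(1)>1$. By stability, two Lipschitz functions on $\Sigma$ with disjoint supports cannot both satisfy
\begin{equation}\label{unstable}
\int_\Sigma|\nabla\zeta|^2<\int_\Sigma\zeta^2 .
\end{equation}
Take two points of $\Sigma'\cap\{r\geq\lambda/2\}$ at distance $2s\le\lambda/10$. For one of them, say $y$, no function supported in $B(y,s)$ satisfies \eqref{unstable}. Linear cut-off functions give $|\Sigma'\cap B(y,j+1)|\geq2|\Sigma'\cap B(y,j)|$ for $j+1<s$. By Lemma \ref{lem:area},
\[
2^s\lesssim|\Sigma'\cap\{r\geq\lambda/4\}|\lesssim\lambda^m .
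\]
So the connected set $\Sigma'$ has diameter $O(\log\lambda)$ in $M$. It equals $\Sigma$, and $\Omega$ lies in a coordinate ball of comparable diameter. The coordinate position field in \eqref{firstvar} gives $|\Sigma|\le(m+o(1))|\Omega|\lesssim(\diam\Sigma)^m$. Repeating the argument with this area bound shows that $\diam\Sigma=O(1)$.

We now take limits as in the proof of Theorem \ref{thm:bounded}, with $\R^m$ in place of the cone. Here \eqref{shadow} is immediate. The equations $\nabla^2w=\delta_{ij}$ and $|\nabla w|^2=2w$ show that $\Omega_\infty$ is a finite union of disjoint unit balls. As before, $W$ is the union of their boundaries with multiplicity one. These spheres meet in finitely many points, and points have zero capacity since $n\geq2$. If there were two spheres, cutting off their indicator functions near these points would give two functions with disjoint supports that satisfy \eqref{unstable}. So there is one sphere, and Allard's theorem completes the proof.
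\end{proof}

\appendix

\section{A remark on the hypotheses of Theorem \ref{thm:main}}\label{app}

\begin{lemma}
Let $M$ be asymptotically conical with a link $(L,g_L)$ that satisfies \eqref{ricci}. There is a smooth metric on $M$ with the same link for which \eqref{expansion} holds in $C^{2,\alpha}$ for all $\alpha<1$, and which admits a divergent sequence of balls with embedded CMC boundaries. If \eqref{scalar} fails at some point, the expansion can be arranged to hold in $C^k$ for all $k$.
\end{lemma}
\begin{proof}
We may assume that $g=g_C$ outside a compact set. By the theorem of R. Ye \cite{Ye}, every neighborhood of a non-degenerate critical point of the scalar curvature contains a ball with embedded CMC boundary. Fix $p=(1,q)\in C$. It suffices to find functions $\psi$, supported near $p$ and arbitrarily small in the relevant norms, such that the scalar curvature
\[
e^{-2\psi}\big(R_C-2n\Delta\psi-n(n-1)|\nabla\psi|^2\big)
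\]
of $e^{2\psi}g_C$ has a non-degenerate critical point at $p$. We then insert dilated copies of smaller and smaller such perturbations at the points $(4^i,q)$.

In normal coordinates at $p$, let $\psi=\chi(x/s)(P(x)+t|x|^4)$. Here $\chi$ is a cut-off function equal to $1$ near $0$, and $P$ is a homogeneous cubic with $2n\nabla\Delta P(0)=\nabla R_C(p)$. Then $p$ is a critical point. The parameter $t$ changes the Hessian at $p$ by a non-zero multiple of $t\delta_{ij}$, so $p$ is non-degenerate for all but finitely many $t$. For $|t|\le1$ we have $\|\psi\|_{C^{2,\alpha}}=O(s^{1-\alpha})$, which proves the first assertion. If \eqref{scalar} fails at $q$, then $p$ is a minimum point of $R_C\geq0$. We can then take $P=0$, fix $s$, and let $t\to0$.
\end{proof}

\end{document}
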